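# Harmonic map heat flow into Alexandrov spaces with curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the gradient flow of the Dirichlet energy of maps from a closed Riemannian manifold into a compact finite-dimensional Alexandrov space with curvature bounded below. The equation is formulated by means of semiconcave functions on the target. For every initial map of finite energy we construct a global weak solution. It satisfies the energy inequality and is Hölder continuous outside a closed set of parabolic codimension at least two. This extends the theorem of Chen and Struwe to singular targets with no upper curvature bound.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $m\ge1$, and let $X$ be a compact Alexandrov space of finite dimension $n\ge2$ with curvature bounded from below. Examples are closed convex hypersurfaces, quotients of closed manifolds by compact groups of isometries, and compact Gromov–Hausdorff limits of manifolds of fixed dimension with a common lower sectional curvature bound. The singular points of $X$ may be dense, and $X$ need not be a topological manifold.

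On $H^1(M,X)$ we have the Korevaar–Schoen energy $E(w)=\int_M|\nabla w|^2$. Our subject is the existence of the $L^2$-gradient flow of $E/2$, the harmonic map heat flow.

For smooth targets, Eells and Sampson [ES] obtained global smooth solutions when the curvature is non-positive. Without this assumption singularities may form [CD], but Chen and Struwe [CS] constructed global weak solutions which are regular outside a set of parabolic codimension two.

For singular targets the theory rests on upper curvature bounds. Mayer [Ma] and Jost [Jo] constructed the flow into CAT(0) spaces, where $E$ is convex. Its Lipschitz regularity was recently established by Lin, Segatti, Sire and Wang [LSSW] and by Zhang and Zhu [ZZ]; see also [LW, HZZ]. In the static case, the regularity theory of Lytchak and Wenger [LyW2] for energy minimizing discs needs no upper curvature bound. We know of no existence theorem for the flow into general spaces with only a lower bound. There the energy is not convex, and the Bochner inequality used in [CS] is unavailable.

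If $X$ and $u$ are smooth, the flow is characterized by
$$(\partial_t-\Delta)f(u)=-\operatorname{tr}\operatorname{Hess}f(\nabla u,\nabla u)\qquad\text{for all }f\in C^\infty(X).\tag{1.1}$$
An Alexandrov space carries many functions whose Hessian is bounded from above, so one half of (1.1) keeps its meaning. The notation $f''\le\lambda$ is recalled in Section 2.

**Definition 1.1.** A map $u\in H^1_{loc}(M\times[0,\infty),X)$ is a *weak solution* if
$$\iint \phi\,\partial_tf(u)+\nabla\phi\cdot\nabla f(u)+\lambda(u)|\nabla u|^2\phi\ \ge0\tag{1.2}$$
for all $0\le\phi\in C_c^\infty(M\times(0,\infty))$, all Lipschitz $f\colon X\to\mathbb R$ and all continuous $\lambda\colon X\to\mathbb R$ with $f''\le\lambda$.

For a closed smooth target this gives back the usual equation. Indeed, (1.2) applied to $\pm f$ shows that the left-hand side of (1.1) is a locally integrable function. Functions whose Hessian vanishes at a prescribed point then identify it almost everywhere.

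Let $\Pi$ be the pullback of the metric of $X$ under $u$, and let $T=|\nabla u|^2\,\mathrm{Id}-2\Pi$ be the spatial stress tensor. We write $\mathcal P^m$ for the $m$-dimensional Hausdorff measure of the parabolic distance.

**Theorem 1.2.** *There exist $\alpha,C>0$, depending only on $M$ and $X$, with the following property. For every $u_0\in H^1(M,X)$ there is a weak solution $u\in C([0,\infty);L^2(M,X))$ with $u(0)=u_0$ and*
$$E(u(t))+2\int_0^t\!\!\int_M|\partial_tu|^2\le E(u_0)\qquad\text{for all }t\ge0.\tag{1.3}$$
*It is locally $\alpha$-Hölder continuous, in the parabolic distance, outside a relatively closed set $S\subset M\times(0,\infty)$. For all $t>0$,*
$$\mathcal P^m\big(S\cap(M\times(0,t])\big)\le CtE(u_0),\qquad \mathcal H^{m-2}\big(S\cap(M\times\{t\})\big)\le CE(u_0),\tag{1.4}$$
*and $S=\emptyset$ if $m=1$. Moreover,*
$$\iint T:\nabla\xi=2\iint\Pi(\partial_t,\xi)\tag{1.5}$$
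*for every smooth time-dependent vector field $\xi$ on $M$ with compact support in $(M\times(0,\infty))\setminus S$.*

We make no claim of uniqueness, which fails for weak solutions even when $X=\mathbb S^2$ [Co]. Hölder continuity is the natural regularity here: the conformal parametrization of a cone of angle $2\pi\beta<2\pi$ is a static local solution which is exactly $\beta$-Hölder.

We construct $u$ by elliptic regularization. This scheme goes back to Ilmanen [Il], was developed in metric spaces in [RSSS], and was applied to CAT(0) targets in [LSSW]. The last paper also observes that Struwe's monotonicity formula [St] holds for any metric target.

The main work is to bound the oscillation of the approximate solutions by their scaled energy (Theorem 4.1). Inequality (1.2) does not suffice for this. Take a cone of angle at most $\pi$, and send $x$ in the unit disc to the point of a fixed generator at distance $(1+\delta\log|x|)_+$ from the vertex. This map satisfies (1.2), and has oscillation $1$ and energy $2\pi\delta$.

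We show that a failure of the estimate would produce a similar logarithmic neck around a plane of codimension two, and that such a neck contradicts (1.5). The comparison of radial and angular energy around a plane is familiar from the blow-up analysis for smooth targets [Li, NV]. The linearization of the height over the plane is modelled on [Al].

Section 2 collects the facts we need on Sobolev maps and Alexandrov spaces. The approximate solutions are introduced in Section 3. Section 4 contains the oscillation estimate, and Section 5 the proof of Theorem 1.2. Three geometric lemmas are proved in the Appendix.

## 2. Preliminaries

**General notation.** Positive constants $c,C$ depend only on $M$ and $X$, unless a subscript or the text indicates otherwise. We put $\operatorname{dist}_q=\operatorname{dist}(q,\cdot)$ and fix a countable dense set $\mathcal Q\subset X$. The parabolic distance between $z=(x,t)$ and $\tilde z=(\tilde x,\tilde t)$ is $|z-\tilde z|=\max\{\operatorname{dist}(x,\tilde x),|t-\tilde t|^{1/2}\}$.

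**Sobolev maps.** We refer to [KS, Re, LyW1]. A map $w$ into $X$ is in $H^1$ if the functions $\operatorname{dist}_q\circ w$ are in $H^1$ and their gradients have a common majorant in $L^2$. At almost every point,
$$\Pi_w(\xi)=\sup_{q\in\mathcal Q}|\partial_\xi(\operatorname{dist}_q\circ w)|^2$$
is the square of the approximate metric differential. Along almost every line in a chart it is the squared metric speed.

For Alexandrov targets $\Pi_w$ is a quadratic form, by [LyW1, §11] applied on two-dimensional slices. We denote the associated bilinear form by $\Pi_w(\cdot,\cdot)$ and its spatial trace by $|\nabla w|^2$.

We use Rellich's theorem and the lower semicontinuity of $\int\phi\,\Pi_w(\xi)$ for $\phi\ge0$. We also use the Poincaré inequality: for a ball $B$ of radius $r$ and $k\in\{1,2\}$, there is $p\in X$ with $\int_B\operatorname{dist}(w,p)^k\le Cr^k\int_B|\nabla w|^k$.

**Semiconcave functions.** We follow [Pt]. For $\lambda\in\mathbb R$, a Lipschitz function $f$ is $\lambda$-concave if $f(\gamma(s))-\lambda s^2/2$ is concave along unit speed geodesics. If $X$ has boundary, this is required on the double of $X$. For a continuous function $\lambda$, we write $f''\le\lambda$ if $f$ is $(\lambda(p)+\eta)$-concave near $p$ for all $p\in X$ and $\eta>0$. The functions $\operatorname{dist}_q^2$ are $C$-concave.

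A $\lambda$-concave function has a gradient flow $\Phi^\tau$, $\tau\ge0$. It moves points with speed at most $\operatorname{Lip}f$, and $\Phi^\tau$ is $\exp(\lambda\tau)$-Lipschitz. If $\tau\ge0$ is a Lipschitz function, the curve $\tilde\gamma(s)=\Phi^{\tau(s)}(\gamma(s))$ satisfies
$$|\tilde\gamma'|^2\le\exp(2\lambda\tau)\big(|\gamma'|^2+2(f\circ\gamma)'\tau'+(\operatorname{Lip}f)^2\tau'^2\big).\tag{2.1}$$
See [Pt, 2.1.2, 2.1.4, 2.2.1]. These estimates are local: $\lambda$-concavity is needed only along the gradient curves involved and the shortest paths joining them.

**Distance functions as coordinates.** The next three lemmas are proved in the Appendix.

**Lemma 2.1.** *There are finitely many functions $g_i=\operatorname{dist}_{q_i}^2$ such that $|\gamma'|^2\le C\sum_i|(g_i\circ\gamma)'|^2$ a.e., for every absolutely continuous curve $\gamma$ in $X$. Hence every $H^1$ map satisfies*
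$$c\sum_i|\partial_\xi g_i(w)|^2\le\Pi_w(\xi)\le C\sum_i|\partial_\xi g_i(w)|^2.\tag{2.2}$$

**Lemma 2.2.** *Let $w_j,w$ be $H^1$ maps from a bounded Euclidean domain to $X$, and let $\xi$ be a constant vector. Suppose that $w_j\to w$ a.e., and that $\partial_\xi\operatorname{dist}_q^2(w_j)\to\partial_\xi\operatorname{dist}_q^2(w)$ in $L^2$ for all $q\in\mathcal Q$. Then $\Pi_{w_j}(\xi)\to\Pi_w(\xi)$ in $L^1$.*

**Lemma 2.3.** *If $\ell\le c$, every $\ell$-Lipschitz map from a Euclidean unit sphere to $X$ has a $C\ell$-Lipschitz extension to the unit ball.*

## 3. Approximate solutions and the monotonicity formula

### 3.1. Basic facts

Put $E_0=E(u_0)$. For $\varepsilon>0$, the direct method gives a minimizer $v=v_\varepsilon$ of
$$I_\varepsilon(v)=\frac1\varepsilon\int_0^\infty\!\!\int_M\exp(-t/\varepsilon)\big(\varepsilon|\partial_tv|^2+|\nabla v|^2\big),\qquad v(0)=u_0.$$
Comparison with the static map gives $I_\varepsilon(v)\le E_0$.

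**Lemma 3.1.** *With $A(t)=\int_M|\partial_tv|^2$, for a.e. $t>0$ we have*
$$0\le E(v(t))-\varepsilon A(t)\le E_0-2\int_0^tA.\tag{3.1}$$

*Proof.* Let $H=E(v)-\varepsilon A$. Variations by reparametrizations of time give
$$(\exp(-t/\varepsilon)H)'=-\varepsilon^{-1}\exp(-t/\varepsilon)(E(v)+\varepsilon A),$$
that is, $H'=-2A$. The function $\exp(-t/\varepsilon)H$ is integrable and non-increasing, so it decreases to $0$. Therefore $H\ge0$ and $H(0^+)=I_\varepsilon(v)\le E_0$. ∎

As in [Il], we regard $v$ as a translating solution in dimension $d=m+1$:
$$U(x,\sigma,t)=v(x,t+\sqrt\varepsilon\,\sigma),\qquad (x,\sigma)\in M\times\mathbb R,\quad t+\sqrt\varepsilon\,\sigma>0.$$
Until Section 5, the letter $x$ and the operators $\nabla,\Delta$ refer to $M\times\mathbb R$. We write $\Pi=\Pi_U$, $e=|\nabla U|^2$ and $T=e\,\mathrm{Id}-2\Pi$.

For compactly supported spatial vector fields $\xi$ and functions $\phi$, and for $f''\le\lambda$, we claim that
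$$\int T:\nabla\xi=2\int\Pi(\partial_t,\xi),\tag{3.2}$$
$$\int e\,\partial_t\phi=2\int\Pi(\partial_t,\nabla\phi)+\phi\,\Pi(\partial_t),\tag{3.3}$$
$$\int\phi\,\partial_tf(U)+\nabla\phi\cdot\nabla f(U)+\lambda(U)e\phi\ge0\qquad\text{if }\phi\ge0.\tag{3.4}$$

Let $b=\varepsilon^{-1/2}$. Each slice $U(\cdot,t)$ minimizes $\int\exp(-b\sigma)e$ under compactly supported perturbations, and $\Pi(\partial_t,\cdot)=b\,\Pi(\partial_\sigma,\cdot)$. The domain variation generated by $\exp(b\sigma)\xi$ gives (3.2). The choice $\xi=b\phi\,\partial_\sigma$ gives (3.3), because $\partial_te=b\,\partial_\sigma e$ in distributions.

For (3.4), compare the slice with $\Phi^{s\phi\exp(b\sigma)}(U)$, use (2.1), and let $s\downarrow0$. This is the variation used for curves in [Pt, §2.3]. By approximation, (3.4) holds for bounded compactly supported $\phi\ge0$ with $\nabla\phi\in L^2$.

In the rest of Sections 3 and 4, $\lambda\ge0$ is a constant such that all $g_i$ are $\lambda$-concave. By (3.4),
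$$\nu_i=(\partial_t-\Delta)g_i(U)+\lambda e,\qquad\nu=\sum_i\nu_i$$
are non-negative measures.

### 3.2. Monotonicity and its consequences

For $z=(x,t)$ let
$$P_r(z)=B_r(x)\times(t-r^2,t],\qquad D(z,r)=r^{-d}\int_{P_r(z)}e.$$
All cylinders have closure in the domain of $U$ and radius at most a small constant $r_0=r_0(M)$. In normal coordinates $y$ centred at $x$, at time $t-\tau$, we put
$$G_z=\tau^{-d/2}\exp(-|y|^2/4\tau),\qquad R_z=y\cdot\partial_y-2\tau\partial_t.$$

**Lemma 3.2.** *Let $D=D(z_0,2r)$, $z=(x,t)\in P_{3r/2}(z_0)$ and $0<\rho\le r/4$. Then*
$$\operatorname*{ess\,sup}_{t-\rho^2<t'<t}\int_{B_\rho(x)}e(\cdot,t')+\int_{P_\rho(z)}\Pi(\partial_t)\le CD\rho^{d-2},\tag{3.5}$$
$$\int_{P_{r/4}(z)}\Pi(R_z)\,G_z/\tau\le CD.\tag{3.6}$$

*Proof.* This is Struwe's computation. Rescale so that $r=1$. Adding (3.3) and (3.2) with $\xi=\nabla\varphi$ gives
$$\frac d{dt}\int e\varphi=\int e(\partial_t+\Delta)\varphi-2\varphi\,\Pi:\nabla^2\log\varphi-2\varphi\,\Pi(\partial_t+\nabla\log\varphi).$$
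Take $\varphi=\tau G\chi^2$. Here $G$ has pole $(x,t_*)$ with $|t_*-t|\le1/16$, and $\chi$ is a cutoff between $B_{1/3}(x)$ and $B_{1/2}(x)$.

The first two terms cancel, up to an error bounded by $Ce(|y|^2G\chi^2+1)$ on $B_{1/2}(x)$. Also $|y|^2G\le\tau^{1/2}G+C$ and $\partial_t+\nabla\log G=-R/2\tau$. Hence
$$\frac d{dt}\int e\varphi+\frac1{4\tau}\int\Pi(R)G\chi^2\le C\tau^{-1/2}\int e\varphi+C\int_{B_{1/2}(x)}e.$$
Apply Gronwall's lemma, starting from a time in $(t-\frac14,t-\frac18)$ at which $\int_{B_{1/2}(x)}e\le CD$. The choice $t_*=t$ gives (3.6), and $t_*=t'+\rho^2$ bounds the first term of (3.5). The second term is then bounded by (3.3), with $\phi$ the square of a cutoff. ∎

By (3.5) and the Poincaré inequality, there is $p\in X$ with
$$\int_{P_\rho(z)}\operatorname{dist}(U,p)^2\le CD\rho^{d+2}.\tag{3.7}$$
The same holds on $P_{5r/4}(z_0)$. Next define
$$A_\rho(z)=B_\rho(x)\times(t-\rho^2,t-\rho^2/100),\qquad W(z,\rho)=\rho^{-d-2}\int_{A_\rho(z)}\Pi(R_z).$$
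From (3.6) we get
$$\sum_{k\ge0}W(z,2^{-k}\rho)\le CD\qquad(\rho\le r/4).\tag{3.8}$$
For a $1$-Lipschitz function $f$, let $\bar f(z,\rho)$ be the mean of $f(U)$ over $A_\rho(z)$ in normal coordinates. Then $\rho\,\partial_\rho\bar f$ is the mean of $R_zf(U)$, which is bounded by $CW(z,\rho)^{1/2}$. By (3.8) and the Cauchy–Schwarz inequality,
$$|\bar f(z,\rho)-\bar f(z,\rho')|^2\le CD\log(\rho/\rho')\qquad(\rho'<\rho\le r/4).\tag{3.9}$$

**Lemma 3.3.** *Let $D$ and $z$ be as in Lemma 3.2, let $0<\kappa<1/8$, and let $N\ge4$ be an integer. Put $F=(D/N)^{1/2}+\lambda D$. There is $\rho\in[4^{-N}r,2^{-N}r]$ such that $Q=B_\rho(x)\times(t-\rho^2,t-\kappa\rho^2)$ satisfies*
$$\nu(Q)\le C_\kappa F\rho^d,\qquad\int_{Q\cap\{\operatorname{dist}(U,p)<a\}}e\le C_\kappa aF\rho^d\quad\text{for all }p\in X,\ a>0.\tag{3.10}$$

*Proof.* Let $r=1$. By (3.6) there is $\rho=2^{-k}$, $N\le k\le2N$, for which the slab $\{\kappa\rho^2<\tau<\rho^2\}$ contributes at most $C_\kappa D/N$ to the integral in (3.6). Let $\chi$ be a cutoff between $B_{1/8}(x)$ and $B_{1/4}(x)$, and write $g=g_i(U)$. Then
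$$\Theta:=G_z\chi\,\partial_tg+\nabla(G_z\chi)\cdot\nabla g=-\frac{G_z\chi}{2\tau}R_zg+G_z\nabla\chi\cdot\nabla g.$$
By the choice of $\rho$ and by (3.5), the integral of $|\Theta|+\lambda eG_z\chi$ over the slab is at most $C_\kappa F$. Since $G_z\ge c_\kappa\rho^{-d}$ on $Q$, testing $\nu_i$ with $G_z\chi$ on the slab gives the first inequality.

Let $\beta$ be the truncation of $s\mapsto g_i(p)+a\operatorname{Lip}g_i-s$ to the range $[0,2a\operatorname{Lip}g_i]$. Testing (3.4) with $\beta(g)G_z\chi$ on the slab gives
$$\int|\beta'(g)|\,|\nabla g|^2G_z\chi\le C_\kappa aF.$$
Sum over $i$ and use (2.2). ∎

By (3.5), the part of $P_\rho(z)$ outside $Q$ satisfies
$$\int_{P_\rho(z)\setminus Q}e\le C\kappa D\rho^d.\tag{3.11}$$

All these estimates keep their constants when the domain is magnified. They also keep them when the distance of $X$ and the functions $g_i$ are divided by a number $a>0$, provided $\lambda$ is replaced by $a\lambda$.

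**Lemma 3.4.** *Let $\bar r,\eta>0$ and $0<\vartheta<1$. Suppose that whenever $r\le\bar r$ and $D(z,2r)\le\eta$, there is $\rho\in[\vartheta r,r]$ with $D(z,\rho)\le\frac12D(z,2r)$. Then there is $\alpha=\alpha(\vartheta)>0$ such that $r\le\bar r$ and $D(z_0,2r)\le c\eta$ imply*
$$\operatorname{dist}(U(z),U(\tilde z))\le C_\vartheta D(z_0,2r)^{1/2}\big(|z-\tilde z|/r\big)^\alpha\qquad(z,\tilde z\in P_r(z_0)).\tag{3.12}$$

*Proof.* By Lemma 3.2, $D(z,r/4)\le\eta$ for all $z\in P_{3r/2}(z_0)$. Iteration gives $D(z,\rho)\le C_\vartheta(\rho/r)^{2\alpha}D(z_0,2r)$. Now use (3.7) and Campanato's argument. ∎

## 4. The oscillation estimate

Let $\omega(z,r)=\operatorname{diam}U(P_r(z))$. This section is devoted to the following result.

**Theorem 4.1.** *There are $\eta_1,K>0$, depending only on $M$ and $X$, such that $D(z,2r)\le\eta_1$ implies $\omega(z,r)^2\le KD(z,2r)$.*

### 4.1. Small scales

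On balls of radius at most $\sqrt\varepsilon$ the weight $\exp(-b\sigma)$ varies by a bounded factor. There we can use comparison maps, in the spirit of [SU].

**Lemma 4.2.** *Let $\rho\le\sqrt\varepsilon$. Suppose that a slice $V=U(\cdot,t)$ satisfies $\int_{B_s}e\le cs^{d-2}$ for all balls $B_s\subset B_\rho$, with $c$ sufficiently small. Then, for $0<\eta<1/4$,*
$$\int_{B_{\rho/2}}e\le C\eta\int_{B_\rho}e+C_\eta\rho^{-d}\Big(\int_{B_\rho}\sqrt e\Big)^2.$$

*Proof.* We work in normal coordinates, rescaled so that $\rho=1$. Choose $R\in[\frac12,1]$ such that $B_R\setminus B_{R-\eta}$ carries at most the fraction $C\eta$ of the energy.

Let $\beta(x)=R-|x|$. Take a Whitney triangulation of $B_R$ by uniformly non-degenerate simplices $\Sigma$, with $c\beta\le\operatorname{diam}\Sigma\le\beta/10$ on $\Sigma$. Let $B_\Sigma$ be a ball with centre $x_\Sigma\in\Sigma$ and radius $r_\Sigma=\beta(x_\Sigma)/2$. These balls have bounded overlap. By assumption, the numbers $\ell_\Sigma=r_\Sigma^{1-d}\int_{B_\Sigma}\sqrt e$ are small.

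To each vertex $a$ assign the point $p_a\in X$ given by the $L^1$ Poincaré inequality on $B_{\beta(a)/10}(a)$. For vertices $a,a'$ of $\Sigma$, the Poincaré inequality on $B_\Sigma$ gives $\operatorname{dist}(p_a,p_{a'})\le C\ell_\Sigma$. Extend over the skeleta by Lemma 2.3. We obtain a map $\tilde V$ with
$$|\nabla\tilde V|\le C\ell_\Sigma/r_\Sigma\ \text{ on }\Sigma,\qquad\int_\Sigma\operatorname{dist}(\tilde V,V)^2\le Cr_\Sigma^2\int_{B_\Sigma}e.$$
Thus $\tilde V\in H^1(B_R)$ and $\operatorname{dist}(\tilde V,V)/\beta\in L^2$, so $\tilde V$ and $V$ have the same trace. Minimality gives
$$\int_{B_R}e\le C\sum_\Sigma r_\Sigma^{d-2}\ell_\Sigma^2.$$
The simplices with $B_\Sigma\subset B_R\setminus B_{R-\eta}$ contribute at most $C\eta\int_{B_1}e$. The others have $r_\Sigma\ge c\eta$ and give the second term. ∎

**Proposition 4.3.** *There are $\eta_0,K_0>0$ such that, if $r\le\sqrt\varepsilon$ and $D(z,2r)\le\eta_0$, then $U$ is continuous on $P_r(z)$ and $\omega(z,r)^2\le K_0D(z,2r)$.*

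*Proof.* We verify the hypothesis of Lemma 3.4 with $\bar r=\sqrt\varepsilon$. Let $D=D(z,2r)$. Take $\rho$ and $Q$ from Lemma 3.3, and $p$ from (3.7). Split $Q$ according to whether $\operatorname{dist}(U,p)<\Lambda\sqrt D$. Chebyshev's inequality and (3.10) give
$$\rho^{-d-1}\int_Q\sqrt e\le\gamma\sqrt D,\qquad\gamma=C\Lambda^{-1}+C_\kappa\Lambda^{1/2}\big(N^{-1/2}+\lambda\sqrt D\big)^{1/2}.$$
For small $D$, Lemma 4.2 applies on almost every slice, by (3.5). Moreover $\int_{B_\rho}\sqrt e\le C\rho^{d-1}\sqrt D$ on these slices. Integrating in time and using (3.11), we find
$$D(z,\rho/2)\le(C\kappa+C\eta+C_\eta\gamma)D.$$
The factor is at most $1/2$ if we choose, in this order, $\kappa$ and $\eta$ small, $\Lambda$ large, $N$ large and $D$ small. ∎

In particular, by Lemma 3.2, $U$ is continuous on $P_{3r/2}(z)$ whenever $D(z,2r)$ is small, with no restriction on $r/\sqrt\varepsilon$.

### 4.2. Selecting a cylinder

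Below, $P_r$ denotes the cylinder $P_r(0)$ in $\mathbb R^d\times\mathbb R$.

**Lemma 4.4.** *Suppose that Theorem 4.1 is false. Then along a sequence $\delta\to0$ there are maps $U$ on $P_{16}$, obtained from approximate solutions by rescaling domain and target, for which $\lambda\to0$ and the following holds with $\mu=\delta^{-1}e\,dx\,dt$.*

*(a) $\omega(z,s)^2\le s^{-d}\mu(P_{2s}(z))\le C$ for $z\in P_8$ and $s\le1$.*

*(b) $\mu(P_1)\ge c$, and $\int_{B_8}e(\cdot,t)\le C\delta$ for a.e. $t\in(-64,0)$.*

*(c) $\int_{P_8}\Pi(\partial_t)\le C\delta^2$, and $\int_{P_8}W(z,8s)\,d\mu(z)\le C\delta^2/s$ for all $s=2^{-l}$, $l\ge0$.*

*(d) There are sets $Z$ such that, for each $s=2^{-l}$ and all small $\delta$,*
$$\mu(P_s(z))\ge cs^d\ \text{ for }z\in Z,\qquad\nu\big(P_8\cap\{\operatorname{dist}(\cdot,Z)>s\}\big)\le C\delta^2/s.$$

*(e) The metric of $B_{16}$ differs from the Euclidean one by $O(2^{-c/\delta})$ in $C^3$.*

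*Proof.* **Step 1: normalization.** Fix a small $\delta$, and call $(z,r)$ *bad* if $\omega(z,r)^2>D(z,2r)/\delta$. By assumption, some approximate solution has a bad pair $(z_0,r)$ with $D(z_0,2r)\le\delta^2$.

If there is a bad pair $(z,\rho)$ with $z\in P_{5r/4}(z_0)$ and $\rho\le r/16$, replace $(z_0,r)$ by it and repeat. The centres stay in the original cylinder $P_{3r/2}(z_0)$, so the scaled energies stay below $C\delta^2$. By Proposition 4.3 the process stops.

Rescale the domain so that the final radius is $1$. Divide the distance of $X$ and the $g_i$ by $(D(z_0,2)/\delta)^{1/2}$. Now $D(z_0,2)=\delta$, $\lambda\le C\sqrt\delta$ and $\omega(z_0,1)>1$. Moreover,
$$\omega(z,\rho)^2\le\rho^{-d}\mu(P_{2\rho}(z))\le C\qquad(z\in P_{5/4}(z_0),\ \rho\le1/16).\tag{4.1}$$

**Step 2: the set $Z$.** Choose $z_1,z_2\in P_1(z_0)$ whose images are at distance greater than $1$, and let $f=\operatorname{dist}_{U(z_1)}$. By (3.7) on $P_{5/4}(z_0)$, the two means $\bar f(z_i,1/16)$ differ by at most $C\sqrt\delta$. So one of the two points, which we call $z_*=(x_*,t_*)$, satisfies
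$$|f(U(z_*))-\bar f(z_*,1/16)|\ge1/3.$$

Let $N=\lfloor c_0/\delta\rfloor$ with $c_0$ small. By (3.9), $\omega(z_*,\rho)\ge1/4$ for $4^{-N-1}\le\rho\le1/16$. Then (4.1) gives $\mu(P_{\rho/2}(z_*))\ge c\rho^d$ for $4^{-N}\le\rho\le2^{-N}$.

Apply Lemma 3.3 at $z_*$, obtaining a radius $\rho_0$ and a set $Q$. Here $F\le C\delta$. We fix $\kappa$ so small that, by (3.11), the set $Q'=Q\cap P_{\rho_0/2}(z_*)$ has $\mu(Q')\ge c\rho_0^d$. Take $p$ from (3.7) on $P_{2\rho_0}(z_*)$, and put
$$Z=\{z\in Q:\operatorname{dist}(U(z),p)\ge a\}.$$
For a sufficiently small constant $a$, (3.10) yields
$$\mu(Z\cap Q')\ge c\rho_0^d,\qquad\nu(Q)\le C\delta\rho_0^d.\tag{4.2}$$

For $f=\operatorname{dist}_p$ and $z\in Z$ we have $f(U(z))\ge a$ and $\bar f(z,\rho_0)\le C\sqrt\delta$. Let $L=\lfloor c_1/\delta\rfloor$, with $c_1$ small in terms of $a$. By (3.9), $\omega(z,\rho)\ge a/2$ for $8^{-L-1}\rho_0\le\rho\le\rho_0$. Hence, by (4.1),
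$$\mu(P_\rho(z))\ge c\rho^d\qquad(z\in Z,\ 8^{-L}\rho_0\le\rho\le\rho_0).\tag{4.3}$$

**Step 3: averaging over points and scales.** For $z\in Z\cap Q'$ and $L\le k<2L$, let $r_k=2^{-k}\rho_0$ and $P=P_{8r_k}(z)\subset Q$. Define $\mathcal E(z,k)$ by
$$r_k^d\,\mathcal E(z,k)=r_k^2\int_P\Pi(\partial_t)+\sum_{l\ge0}2^{-l}\Big(\int_PW(\cdot,2^{3-l}r_k)\,d\mu+\nu\big(P\cap\{\operatorname{dist}(\cdot,Z)>2^{-l}r_k\}\big)\Big).$$
For a given $\tilde z$, the centres $z$ with $\tilde z\in P$ have $\mu$-measure at most $Cr_k^d$. There are no such centres unless $\operatorname{dist}(\tilde z,Z)\le8r_k$. So for fixed $l$, the point $\tilde z$ enters the last term for at most $l+4$ values of $k$.

By Fubini's theorem, (3.5), (3.8) and (4.2),
$$\sum_k\int_{Z\cap Q'}\mathcal E(z,k)\,d\mu(z)\le C\Big(\rho_0^2\int_Q\Pi(\partial_t)+\delta\mu(Q)+\nu(Q)\Big)\le C\delta\rho_0^d.$$
Since $L\,\mu(Z\cap Q')\ge c\rho_0^d/\delta$, some pair satisfies $\mathcal E(z,k)\le C\delta^2$.

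Take normal coordinates at this point and rescale $r_k$ to $1$. Then (a) follows from (4.1), and (b) from (4.3) and (3.5). The bound on $\mathcal E$ and (4.3) give (c) and (d). Finally, (e) holds because $r_k\le2^{-L}$. ∎

We shall show that no such sequence exists. By (e), replacing the metric by the Euclidean one changes each identity below by $o(\delta^j)$ for every $j$. We therefore compute in the Euclidean metric and omit these errors. We pass to subsequences freely. Constants may now depend on test functions and on limit objects, but not on $\delta$, nor on $s$ unless $s$ is said to be fixed.

### 4.3. Identifying the energy near a plane

**Step 1: the plane.** Let $I=(-60,-2)$ and $\bar\Pi=\int_{B_7\times I}\Pi$. For $z,\tilde z\in P_1$, the field $R_z-R_{\tilde z}$ is the constant vector $(\tilde x-x,2(\tilde t-t))$. Hence
$$\bar\Pi(x-\tilde x)\le C\big(W(z,8)+W(\tilde z,8)+\delta^2\big).$$
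Integrating and using (c), we get $\bar\Pi:\Gamma\le C\delta^2$, where
$$\Gamma=\iint_{P_1\times P_1}(x-\tilde x)\otimes(x-\tilde x)\,d\mu\,d\mu.$$
By (a), the points of $P_1$ whose spatial part is within $s$ of a given affine $(d-3)$-plane have $\mu$-measure at most $Cs$. Together with (b), this shows that $\Gamma$ has at least $d-2$ eigenvalues bounded below by $c$.

Rotate coordinates so that $x=(x',y)\in\mathbb R^2\times\mathbb R^{d-2}$, with the $y$-axes along the corresponding eigenvectors. Indices $a,b$ refer to $x'$ and the index $k$ to $y$. If $d=2$, the variable $y$ is absent. We have shown that
$$\int_{B_7\times I}e^\top\le C\delta^2,\qquad e^\top:=\Pi(\partial_t)+\sum_k\Pi(\partial_k).\tag{4.4}$$

Let $z=(x_z,t_z)$ and $s\le1$. Put $\zeta=(1-|x-x_z|^2/36s^2)_+$ and $Y=x'-x_z'$. Then
$$T:\nabla(\zeta^2Y)=2\zeta^2\sum_k\Pi(\partial_k)-\frac{\zeta}{9s^2}\big(e|Y|^2-2\Pi(Y,x-x_z)\big).$$
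On $A_{8s}(z)$ we have $\Pi(Y)+\Pi(x-x_z)\le C\Pi(R_z)+Cs^2e^\top$. Thus (3.2) gives, for every interval $I'\subset(t_z-64s^2,t_z-s^2)$,
$$\int_{B_{5s}(x_z)\times I'}|x'-x_z'|^2e\le Cs^{d+2}W(z,8s)+Cs^2\int_{B_{6s}(x_z)\times I'}e^\top.\tag{4.5}$$

By (b) and (c), some $z\in P_1$ has $W(z,8)\le C\delta^2$. Translate so that $x_z=0$, and write $\varrho=|x'|$. Then (4.4) holds on $B_6\times I$, and
$$\int_{B_5\times I}\varrho^2e\le C\delta^2.\tag{4.6}$$

Let $\mu\rightharpoonup\mu_\infty$. By (3.3) and (c), $\mu_\infty$ is independent of $t$. In $B_5\times I$ it is supported on $\{x'=0\}$, by (4.6). It is independent of $y$ there, by (4.4) and (3.2) with $\xi=\phi\,\partial_k$. Therefore
$$\mu_\infty=\theta\,dy\,dt\quad\text{on }\{x'=0\}\cap(B_5\times I)$$
for a constant $\theta$, and (b) gives $\theta>0$.

From now on we work in $\{\varrho<3\}\times\mathcal O$, where $\mathcal O=\{|y|<3\}\times I$. Let $\chi_s=\chi(\varrho/s)$, where $\chi$ is smooth and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

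**Step 2: the height function.** For test functions $q(x')$ and $\psi(y,t)$, combine (3.3) for $\phi=q\psi$ with (3.2) for $\xi=\psi\nabla q-q\nabla\psi$. The mixed terms of $T:\nabla\xi$ cancel, and we obtain
$$\int eq\,(\partial_t+\Delta)\psi-\psi\,T:\nabla^2q=\int q\big(2\Pi:\nabla^2\psi+4\Pi(\partial_t,\nabla\psi)+2\psi\,\Pi(\partial_t)\big).\tag{4.7}$$
By (4.4), the right-hand side is at most $C\delta^2\sup|q|$ in absolute value.

By (4.6), every Borel set $\mathcal B$ satisfies
$$\delta^{-3/2}\int_{\mathcal B}\varrho\,e\le C\mu(\mathcal B)^{1/2}.\tag{4.8}$$
So the vector measures $\delta^{-3/2}x'e\,dx\,dt$ converge to $h\mu_\infty$ for some $h\in L^2(\mathcal O,\mathbb R^2)$.

Take $q=x_a\chi_1$ in (4.7). Then $\nabla^2q$ is supported in $\{\varrho\ge1\}$, where the energy is $O(\delta^2)$. Dividing by $\delta^{3/2}$, we find $\int h(\partial_t+\Delta)\psi=0$. Thus $h$ solves the heat equation and is smooth.

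Fix $\psi\in C_c^\infty(\mathcal O)$ with $\psi\ge0$ and $\int\psi=1$. We write
$$\operatorname{Lim}=\limsup_{s\to0}\ \limsup_{\delta\to0},$$
where $s$ runs through the numbers $2^{-l}$.

**Step 3: the energy concentrates on the graph of $\sqrt\delta\,h$.** We claim that
$$\operatorname{Lim}\ \delta^{-2}\int_{\{\varrho<s\}\times\operatorname{supp}\psi}|x'-\sqrt\delta\,h|^2e=0.\tag{4.9}$$
Cover $\operatorname{supp}\psi$ by the cylinders $\mathcal O_j=\{|y-y_j|<s\}\times(t_j-s^2,t_j)$ of a parabolic grid. For small $\delta$, the cylinder $P^j=P_s((0,y_j),t_j+2s^2)$ has $\mu(P^j)\ge cs^d$. It therefore contains a point $z_j$ with
$$s^dW(z_j,8s)\le C\int_{P^j}W(\cdot,8s)\,d\mu.$$
Apply (4.5) at $z_j$ with $I'=(t_j-s^2,t_j)$, and sum over $j$. By bounded overlap, (c) and (4.4),
$$\sum_j\int_{\{\varrho<s\}\times\mathcal O_j}|x'-c_j|^2e\le Cs\delta^2,$$
where $c_j=x'_{z_j}$.

This inequality persists if $c_j$ is replaced by the $\mu$-mean of $x'$ over $\{\varrho<s\}\times\mathcal O_j$. With this choice, $c_j/\sqrt\delta$ converges to the mean of $h$ over $\mathcal O_j$. Indeed, by (4.8) no mass accumulates on the boundary of that set. Since $h$ is smooth, the upper limit in $\delta$ in (4.9) is at most $Cs$. This proves the claim.

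**Step 4: the tangential energy.** We claim that, for fixed $s$,
$$\liminf_{\delta\to0}\ 2\delta^{-2}\int\psi\chi_s\sum_k\Pi(\partial_k)\ge\theta\int_{\mathcal O}\psi|\nabla h|^2.\tag{4.10}$$
For $\phi\in C_c^\infty(\mathcal O)$, use (3.2) with $\xi=x_a\chi_s\phi\,\partial_b$ and with $\xi=x_a\chi_s\phi\,\partial_k$. Since $\int\varrho e=O(\delta^{3/2})$ and $\int\varrho\sqrt{e\,e^\top}=O(\delta^2)$, we obtain, respectively,
$$2\delta^{-1}\int\phi\chi_s\Pi(\partial_a,\partial_b)\to\theta\,(\partial_a\cdot\partial_b)\int\phi,$$
$$2\delta^{-3/2}\int\phi\chi_s\Pi(\partial_k,\partial_a)\to\theta\int h_a\partial_k\phi=-\theta\int\phi\,\partial_kh_a.$$
Now expand the inequality
$$0\le2\delta^{-2}\int\psi\chi_s\sum_k\Pi\Big(\partial_k+\sqrt\delta\sum_a(\partial_kh_a)\partial_a\Big).$$
The mixed terms tend to $-2\theta\int\psi|\nabla h|^2$, and the terms quadratic in $\nabla h$ tend to $\theta\int\psi|\nabla h|^2$. This proves (4.10).

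Let $\mathbf n=x'/\varrho$, and let $\mathbf n^\perp$ be its rotation by a right angle in the $x'$-plane.

**Lemma 4.5.** $\displaystyle\operatorname{Lim}\ \delta^{-2}\int\psi\,\varrho|\chi_s'|\big(\Pi(\mathbf n)-\Pi(\mathbf n^\perp)\big)\le0.$

*Proof.* The measures $\delta^{-2}(\varrho^2e+e^\top)\,dx\,dt$ converge to a finite measure. Dominated convergence for this measure on $\{\varrho>0\}$ shows that, over $\operatorname{supp}\psi$,
$$\operatorname{Lim}\ \delta^{-2}\Big(s^2\int_{s\le\varrho\le2}e+\int_{s\le\varrho\le2s}e^\top\Big)=0.\tag{4.11}$$

Use (4.7) with $q=\chi_1\int_0^\varrho r\chi(r/s)\,dr$. Then $0\le q\le2s^2$, and $q=\varrho^2/2$ for $\varrho\le s$. For $\varrho\ge1$ we have $|\nabla^2q|\le Cs^2$. For $\varrho\le1$,
$$T:\nabla^2q=2\chi_s\sum_k\Pi(\partial_k)+\varrho|\chi_s'|\Big(\Pi(\mathbf n)-\Pi(\mathbf n^\perp)-\sum_k\Pi(\partial_k)\Big).$$
By (4.11), the quantity in the statement equals
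$$\operatorname{Lim}\ \delta^{-2}\Big(\int_{\varrho<s}\tfrac12\varrho^2e\,(\partial_t+\Delta)\psi-2\int\psi\chi_s\sum_k\Pi(\partial_k)\Big).$$
By (4.9) and the heat equation for $h$, the first term tends to
$$\frac\theta2\int|h|^2(\partial_t+\Delta)\psi=\theta\int\psi|\nabla h|^2.$$
We conclude by (4.10). ∎

### 4.4. Identifying the energy away from the plane

**Lemma 4.6.** $\displaystyle\operatorname{Lim}\ \delta^{-2}\int\psi\,\varrho|\chi_s'|\,\Pi(\mathbf n^\perp)=0.$

*Proof.* Fix $i$, and let $w_\delta=(g_i(U)-c_\delta)/\delta$, where the constant $c_\delta$ makes the mean of $w_\delta$ over $\{1<\varrho<3\}\times\mathcal O$ vanish. By (4.4) and (4.6), $w_\delta$ is bounded in $H^1(\{s<\varrho<3\}\times\mathcal O)$ for each fixed $s$.

Apply the planar Hardy inequality $\int f^2\le\int\varrho^2|\partial_\varrho f|^2$ to $f=\chi_1w_\delta$. With (4.6), it shows that $w_\delta$ is bounded in $L^2(\{\varrho<3\}\times\mathcal O)$. Let $w$ be its weak limit. We have
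$$(\partial_t-\Delta)w_\delta=\delta^{-1}\nu_i-\lambda\mu.\tag{4.12}$$

Let $\mathcal K$ be a compact set disjoint from $\{x'=0\}$. The first part of (d) shows that $Z$ stays at a positive distance from $\mathcal K$, since otherwise $\mu_\infty$ would have mass off the plane. By the second part of (d) and by (4.6), the right-hand side of (4.12) has total variation $O(\delta)$ on $\mathcal K$.

Since $\lambda\to0$, it follows that $(\partial_t-\Delta)w$ is a non-negative measure supported on $\{x'=0\}$. Such a measure is invariant under rotations of $x'$. Hence $(x_1\partial_2-x_2\partial_1)w$ solves the heat equation across the plane, and is smooth. It has mean zero on circles around the plane, so it vanishes at $x'=0$. Therefore $\partial_{\mathbf n^\perp}w$ is bounded on $\{0<\varrho<1\}\times\operatorname{supp}\psi$.

We next show that $\nabla w_\delta\to\nabla w$ in $L^2_{loc}$ off the plane. By (a) and (4.6), the oscillation of $\delta w_\delta$ tends to zero on small fixed cylinders there. Its $L^2$ norm also tends to zero, so $\delta w_\delta\to0$ locally uniformly off the plane.

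Let $\phi\ge0$ be a test function supported off the plane, where $w$ is smooth and caloric. Testing (4.12) with $\phi(w_\delta-w)$ gives
$$\int\phi|\nabla(w_\delta-w)|^2\le C\delta\sup_{\operatorname{supp}\phi}|w_\delta-w|+\frac12\int(w_\delta-w)^2(\partial_t+\Delta)\phi.$$
Both terms tend to zero, the second by Rellich's theorem.

By (2.2), the upper limit in $\delta$ of the quantity in the statement is therefore at most $Cs^2$. ∎

*Proof of Theorem 4.1.* Suppose that the theorem is false, and take the sequence of Lemma 4.4. Lemmas 4.5 and 4.6 give
$$\operatorname{Lim}\ \delta^{-2}\int\psi\,\varrho|\chi_s'|\,\Pi(\mathbf n)=0.\tag{4.13}$$
By (a), the functions $\beta_i=\sup g_i(U)-g_i(U)$ take values in $[0,C]$. Test (3.4) for $f=g_i$ with $\beta_i\psi\chi_s$, and sum over $i$. Using (2.2), and absorbing the term that contains $\lambda$, we get
$$\int\psi\chi_se\le C\int\psi|\chi_s'|\,\Pi(\mathbf n)^{1/2}+C\int_{\{\varrho<2s\}\times\mathcal O}(e^\top)^{1/2}.$$
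Note that $\int_{\mathbb R^2}|\chi_s'|/\varrho=2\pi$. By the Cauchy–Schwarz inequality and (4.4),
$$\int\psi\chi_s\,d\mu\le C\Big(\delta^{-2}\int\psi\,\varrho|\chi_s'|\,\Pi(\mathbf n)\Big)^{1/2}+Cs.$$
The left-hand side tends to $\theta>0$ as $\delta\to0$. This contradicts (4.13). ∎

**Corollary 4.7.** *There are $\eta_2,\alpha>0$ such that (3.12) holds whenever $D(z_0,2r)\le\eta_2$, with constants depending only on $M$ and $X$.*

*Proof.* Let $0<D=D(z,2r)\le\eta_1$. Apply Lemma 3.3 with $p=U(z)$ and $a=2\sqrt{KD}$. By Theorem 4.1 and (3.11),
$$D(z,\rho)\le\big(C\kappa+C_\kappa\sqrt K\,(N^{-1/2}+\lambda\sqrt D)\big)D.$$
Choose $\kappa$ small, then $N$ large and $D$ small, and use Lemma 3.4. ∎

## 5. Existence of solutions

We now prove Theorem 1.2. Here $x$ again denotes a point of $M$.

### 5.1. The limit map and the singular set

By (3.1), $2\int_0^\infty A\le E_0$. Moreover, for $t\ge0$ and $s>0$,
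$$\frac1s\int_t^{t+s}E(v_\varepsilon)+2\int_0^tA\le E_0+\frac{\varepsilon E_0}{2s}.\tag{5.1}$$
So $v_j=v_{\varepsilon_j}$ converges in $L^2_{loc}$ to a map $u$ along a sequence $\varepsilon_j\to0$. The $v_j$ are uniformly $\frac12$-Hölder as curves in $L^2(M,X)$. Hence so is $u$, and $u(0)=u_0$. Letting $j\to\infty$ and then $s\to0$ in (5.1), we obtain (1.3) by lower semicontinuity.

We may assume that
$$(|\nabla v_j|^2+\varepsilon_j|\partial_tv_j|^2)\,dx\,dt\rightharpoonup\mathfrak m.$$
By (5.1), $\mathfrak m(M\times[t,t+s])\le sE_0$. Let $C_r(z)=\overline B_r(x)\times[t-r^2,t+r^2]$ and $\eta_3=2^{-d}\eta_2$, and define
$$S=\big\{z=(x,t):\ \mathfrak m(C_r(z))\ge\eta_3r^m\ \text{ for all }0<r<\min\{r_0,\sqrt t\}\big\}.$$
This set is relatively closed, because $z\mapsto\mathfrak m(C_r(z))$ is upper semicontinuous.

Let $0<t_1\le t_2$, and let $r$ be small. A disjoint family of cylinders $C_r(z)$ centred in $S\cap(M\times[t_1,t_2])$ has at most
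$$\eta_3^{-1}(t_2-t_1+2r^2)E_0\,r^{-m}\tag{5.2}$$
members. Taking maximal families gives both bounds in (1.4). If $m=1$, the choice $t_1=t_2$ shows that $S=\emptyset$.

### 5.2. Strong convergence and its consequences

Let $z=(x,t)\notin S$, and choose $r$ with $\mathfrak m(C_r(z))<\eta_3r^m$. Let $U_j$ be the translating solution associated with $v_j$, and put $z'=((x,0),t+r^2/32)$. For large $j$, the map $U_j$ satisfies $D(z',r/2)\le\eta_2$.

By Corollary 4.7, the $U_j$ are uniformly $\alpha$-Hölder on $P_{r/4}(z')$, which is a neighbourhood of $((x,0),t)$. They converge there uniformly to $u$, regarded as independent of $\sigma$. In particular, $u$ is $\alpha$-Hölder near $z$.

Let $g=\operatorname{dist}_q^2$. By (3.4), the measures $(\partial_t-\Delta)g(U_j)$ have locally bounded total variation in this neighbourhood. Test the difference of two of them with $\phi\,(g(U_j)-g(U_l))$. By uniform convergence, $\nabla g(U_j)$ is a Cauchy sequence in $L^2_{loc}$. Lemma 2.2 and polarization now give
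$$\Pi_{U_j}(\xi,\xi')\to\Pi_u(\xi,\xi')\quad\text{in }L^1_{loc}\tag{5.3}$$
for all smooth spatial fields $\xi,\xi'$. We can thus pass to the limit in (3.4) and integrate out $\sigma$. By a partition of unity, (1.2) holds for all $\phi$ supported off $S$.

Now let $\phi$ be a general test function. By (5.2), the parabolic $2r$-neighbourhood of $S\cap\operatorname{supp}\phi$ has measure $O(r^2)$. Choose a smooth function $0\le\chi_r\le1$ which vanishes near $S\cap\operatorname{supp}\phi$, equals $1$ outside that neighbourhood, and satisfies $|\nabla\chi_r|\le C/r$. Then $\nabla\chi_r\rightharpoonup0$ in $L^2$.

No time derivative falls on the test function in (1.2). So we may test with $\phi\chi_r$ and let $r\to0$. This shows that $u$ is a weak solution.

It remains to prove (1.5). The left-hand side of (3.2) converges by (5.3). For the right-hand side, let $\phi\ge0$ be a cutoff equal to $1$ on $\operatorname{supp}\xi$. Apply lower semicontinuity to $\int\phi\,\Pi_{U_j}(\xi+s\partial_t)$ and subtract (5.3). Since $\int\phi\,\Pi_{U_j}(\partial_t)$ is bounded,
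$$\liminf_j\ 2s\int\Pi_{U_j}(\partial_t,\xi)\ge2s\int\Pi_u(\partial_t,\xi)-O(s^2).$$
Letting $s\to0$ from both sides shows that the right-hand side of (3.2) converges as well. Integrating out $\sigma$ gives (1.5). ∎

## A. Appendix

We use the basic theory of Alexandrov spaces [BGP, Pt]. The tangent cone $T_p$ is the limit of the rescalings of $X$ at $p$. It is non-negatively curved, and its unit sphere $\Sigma_p$ has dimension $n-1$. Angles between shortest paths are at least the corresponding comparison angles.

Let $\gamma$ be an absolutely continuous curve. At almost every $s$ it is metrically differentiable [Ki], and all the functions $\operatorname{dist}_q\circ\gamma$, $q\in\mathcal Q$, are differentiable. We call such $s$ *regular*.

Let $s$ be regular and $p=\gamma(s)$. Along a sequence $\tau\downarrow0$, the points $\gamma(s\pm\tau)$ converge after rescaling by $1/\tau$ to vectors $v,v^-\in T_p$. Both have length $|\gamma'(s)|$, and their distance is $2|\gamma'(s)|$. Thus $v$ is zero or lies on a line through the vertex. By the first variation formula, for each $q\in\mathcal Q\setminus\{p\}$ there is a direction $\zeta_q$ of a shortest path from $p$ to $q$ with
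$$(\operatorname{dist}_q\circ\gamma)'(s)=-\langle\zeta_q,v\rangle.\tag{A.1}$$

*Proof of Lemma 2.1.* We use Perelman's counting argument [Pe]. Fix $p_0\in X$. For small $\beta>0$ there are at least $c(p_0)\beta^{1-n}$ points $q_i\in\mathcal Q\setminus\{p_0\}$ whose pairwise comparison angles at $p_0$ exceed $\beta$. This remains true at all $p$ near $p_0$, so the directions $\zeta_{q_i}\in\Sigma_p$ are $\beta$-separated.

For every $\xi\in\Sigma_p$ there is a non-contracting map $\Sigma_p\to\mathbb S^{n-1}$ which preserves distances to $\xi$ [BGP, §10]. Hence at most $C(n)\beta^{2-n}$ of the directions satisfy $|\angle(\zeta_{q_i},\xi)-\pi/2|\le\beta$.

Fix $\beta$ so small that this is less than their total number. By (A.1), at every regular $s$ with $\gamma(s)$ near $p_0$, some $i$ satisfies $|(\operatorname{dist}_{q_i}\circ\gamma)'|\ge|\gamma'|\sin\beta$. The functions $\operatorname{dist}_{q_i}$ are bounded below near $p_0$, so we may pass to their squares. Compactness of $X$ completes the proof. ∎

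*Proof of Lemma 2.2.* By (2.2) the functions $\Pi_{w_j}(\xi)$ are equi-integrable. It therefore suffices to prove a.e. convergence along a subsequence on which all the derivatives in the hypothesis converge a.e.

Restricting to lines, we are reduced to the following situation. The parameter $s$ is regular for curves $\gamma_j$ and $\gamma$, the points $p_j=\gamma_j(s)$ converge to $p=\gamma(s)$, and $(\operatorname{dist}_q^2\circ\gamma_j)'(s)\to(\operatorname{dist}_q^2\circ\gamma)'(s)$ for all $q\in\mathcal Q$. We must show that the corresponding vectors satisfy $|v_j|\to|v|$.

By the preceding proof, $|v_j|$ is bounded, and tends to $0$ if $v=0$. So let $v\ne0$. Along a subsequence, the cones $T_{p_j}$ converge to a non-negatively curved cone $\mathcal C$ of dimension at most $n$. We may assume that $v_j\to\hat v$, and that for each $q\in\mathcal Q\setminus\{p\}$ the directions in (A.1) converge to some $\hat\zeta_q$. Then $\langle\hat\zeta_q,\hat v\rangle=\langle\zeta_q,v\rangle$. Moreover, $\angle(\hat\zeta_q,\hat\zeta_{q'})$ is at least the comparison angle of $q$ and $q'$ at $p$.

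Take a countable dense subset of $\Sigma_p$ containing the directions $\xi^+$ of $v$ and $\xi^-$ of $v^-$. For each $\zeta$ in it, choose $q_l\in\mathcal Q$ converging to $\zeta$ in the blow-up $(lX,p)\to T_p$. Let $\iota(\zeta)$ be the limit of $\hat\zeta_{q_l}$ along a common diagonal subsequence. The map $\iota$ is non-contracting, and $\langle\iota(\zeta),\hat v\rangle=\langle\zeta,v\rangle$.

The directions $\iota(\xi^\pm)$ are opposite. The angles from $\zeta$ to $\xi^\pm$ add up to $\pi$, and so do the angles from $\iota(\zeta)$ to $\iota(\xi^\pm)$. Hence $\iota$ preserves both angles. With $\tilde v=|v|\,\iota(\xi^+)$ we get
$$\langle\iota(\zeta),\tilde v\rangle=\langle\zeta,v\rangle=\langle\iota(\zeta),\hat v\rangle.$$
By the splitting theorem, $\hat v$ and $\tilde v$ lie in the Euclidean factor of $\mathcal C$.

If $\hat v\neq\tilde v$, then $\iota$ takes values in the unit sphere of the cone orthogonal to $\hat v-\tilde v$. That sphere contains only $O(\beta^{2-n})$ points which are $\beta$-separated, contradicting $\dim\Sigma_p=n-1$. Thus $|\hat v|=|v|$. ∎

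*Proof of Lemma 2.3.* As in [MY, FMY], we contract by gradient flows of strictly concave functions. The image of the sphere lies in a ball $\overline B(p,2\ell)$. Put
$$f=-\ell^2\sum_i\exp\big((g_i(p)-g_i)/\ell\big).$$
On $B(p,10\ell)$ the exponentials lie between $c$ and $C$, and $f$ is $C\ell$-Lipschitz. Along unit speed geodesics there, Lemma 2.1 gives
$$f''\le\sum_i\exp\big((g_i(p)-g_i)/\ell\big)\big(C\ell-(g_i')^2\big)\le-c$$
for small $\ell$. This also holds on the double of $X$, whose geodesics project to unit speed curves.

Run the gradient flow of $f$ for a small fixed time, so that points of $\overline B(p,2\ell)$ move by at most $\ell$. This gives a $C\ell$-Lipschitz homotopy from our map to a $\vartheta\ell$-Lipschitz map, where $\vartheta<1$ depends only on $X$.

Repeat the construction, placing the $j$-th homotopy on the shell $\{\vartheta^{j+1}\le|x|\le\vartheta^j\}$ for $j\ge0$. The resulting map is $C\ell$-Lipschitz and extends to the origin. ∎
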